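\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\def\C{{\mathbf C}}
\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\A{{\mathbf A}}
\def\F{{\mathbf F}}
\def\Qbar{{\overline{\mathbf Q}}}
\def\cO{{\mathcal O}}
\def\cL{{\mathcal L}}
\def\cS{{\mathcal S}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}
\def\cP{{\mathcal P}}
\def\cD{{\mathcal D}}
\def\tY{{\widetilde{\mathcal Y}}}
\def\HM{H^3_{\mathcal M}}
\def\eqalg{=_{\Qbar^\times}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mthm}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SU}{SU}
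\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\ob}{ob}

\begin{document}

\title{An $S$-integral class number formula for Picard modular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pollack and Shah expressed the derivative at $0$ of the standard $L$-function of a stable generic cusp form on $\mathrm{GU}(2,1)$ as the regulator of a motivic class, under a hypothesis on the central character. In the case that this hypothesis excludes, we construct an infinite family of new classes whose boundaries are supersingular curves. They give a regulator formula for imprimitive $L$-functions, which vanish to arbitrarily high order. No condition is imposed at the bad primes. When the base change is not self-dual, we also prove that the order of vanishing is the dimension of the Bloch--Kato Selmer group.
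\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

If the Euler factors at a finite set $S$ of primes are removed from a Dedekind $\zeta$-function, its order of vanishing at $0$ grows by $\#S$, and the leading term becomes a regulator of $S$-units. Beilinson's conjecture has an extension of the same kind \cite{sree}. For the middle cohomology of a surface $X$, it asks for classes in $\HM(X,\Q(2))$ that are integral outside $S$ and have independent boundaries at the primes of $S$. We study this problem for Picard modular surfaces.

Let $\pi$ be a stable generic cuspidal representation of $\GU(2,1)$ that contributes to $H^2(X)$. Pollack and Shah \cite[Main Theorem 1.1]{ps} constructed one class whose regulator is $L'(\pi\times\nu,\mathrm{Std},0)$ times a Whittaker period. The Dirichlet character $\nu$ can be absorbed into $\pi$, and we do so throughout. Their hypothesis then reads $\omega_\pi|_{Z(\A)}\ne1$, where $Z$ is the group of rational scalars. When $\omega_\pi|_{Z(\A)}=1$, they need a local hypothesis instead.

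In this second case the Euler factor at almost every inert prime has a pole at $0$. One therefore expects infinitely many independent classes, and we construct them. Call an odd inert prime of good reduction \emph{admissible} if $\omega_\pi|_{Z(\A)}=1$ and this pole is simple. When $\omega_\pi|_{Z(\A)}=1$, the admissible primes contain a set of positive density. Here is a short form of our results. Precise statements are in Section \ref{subsec:main}.

\begin{mthm}\label{mthm:main}
Let $\pi$ be a generic cuspidal automorphic representation of $\GU(2,1)$ that contributes to $H^2(X)$ and has trivial central character at infinity. Assume that its twisted base change $\Pi$ is cuspidal. Let $S$ be a finite, possibly empty, set of admissible primes.
\begin{enumerate}
\item The function $L^S(\Pi,s)$ vanishes to order $1+\#S$ at $s=0$. There are $1+\#S$ motivic classes, integral at every finite place outside $S$, whose regulator determinant is the leading coefficient of $L^S(\Pi,s)$ times a Whittaker period, up to $\Qbar^\times$.
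\item If $\omega_\pi|_{Z(\A)}=1$ and $\Pi\not\cong\Pi^\vee$, then $1+\#S$ is also the dimension of the corresponding $\ell$-adic Selmer group, for every prime $\ell\ge5$ of good reduction outside $S$.
\end{enumerate}
\end{mthm}

For $S=\emptyset$, part (1) is the formula of \cite{ps}, with the hypothesis on the central character removed and with an integral class. The main new results are the case $S\neq\emptyset$ and part (2).

\subsection{Motivation}

Beilinson's conjecture predicts a rank as well as a leading term. The theorem of \cite{ps} bounds the rank of motivic cohomology from below by one. Part (1) shows that this rank is infinite when $\omega_\pi|_{Z(\A)}=1$, and gives the predicted lower bound for each $S$. Part (2) gives the predicted upper bound after $\ell$-adic realization. Its proof shows that the Selmer group which plays the role of the ideal class group is finite.

\subsection{Relation to previous work}

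On products of modular curves, classes with a boundary at a single prime were built from modular units by Mildenhall \cite{mild} and Flach \cite{flach}. Flach used them to bound a Selmer group, and Section \ref{sec:selmer} follows his duality argument. Langer \cite{langer} studied the boundary map for Hilbert modular surfaces. We use the notion of integrality of Scholl \cite{scholl1} and an $\ell$-adic criterion of Jannsen and Scholl \cite{scholl2}.

The classes of \cite{ps} were extended to an Euler system by Loeffler, Skinner and Zerbes \cite{lsz}, and Shi \cite{shi} computed regulators for non-trivial coefficients. Selmer bounds obtained from this Euler system, as in \cite{manji}, require a $p$-adic non-vanishing hypothesis. Part (2) above requires none.

Our new classes come from relations among the special cycles of Kudla and Rapoport \cite{kr1,kr2}. We prove that a generating series of such cycles is modular by the method of formal Fourier--Jacobi series, which goes back to Zhang \cite{zhang} and Bruinier--Raum. We use the convergence theorem of Raum \cite{raum}, who also records independent work of Pollack. Howard and Madapusi \cite{hm1,hm2} proved modularity on integral models of orthogonal Shimura varieties. We rely on their theorem for divisors and, as they do, on the embedding trick of Borcherds \cite{borch}. Higher Chow cycles made from Borcherds products have been studied by Ma \cite{ma}. The local decomposition behind Proposition \ref{prop:vertical} and the uncertainty principle in Lemma \ref{lem:local} are modelled on Li--Zhang \cite{lz}. Formula \eqref{eqn:intersect} is a case of the intersection computations of Xiao--Zhu \cite{xz}.

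\subsection{Automorphic representations and differential forms}\label{subsec:setup}

Let $E$ be an imaginary quadratic field of discriminant $-D$. Let $V=E^3$ be the Hermitian space of signature $(2,1)$ used in \cite{ps}, and put $G=\GU(V)$ and $U=\U(V)$. Let $\eta$ be the determinant divided by the similitude. The map $g\mapsto(g/\eta(g),\eta(g))$ gives
\begin{equation}\label{eqn:G}
G\cong\{(u,z)\in U\times\mathrm{Res}^E_\Q\mathbf G_m:\det u=\bar z/z\},\qquad G/Z\cong U.
\end{equation}
For a neat level $K$, we write $Y$ for the Picard modular surface over $E$ and $X$ for its smooth compactification. The boundary $\partial X$ is a disjoint union of CM genus one curves.

We fix $\pi$ as in Main Theorem \ref{mthm:main}, with $\pi_f^K\ne0$. We regard $\Pi$ as the cuspidal representation of $\GL_3(\A_E)$ whose Godement--Jacquet $L$-function is $L(\pi,\mathrm{Std},s)$ at almost all places. We say that $\pi$ \emph{descends} if $\omega_\pi|_{Z(\A)}=1$. Then $\pi$ is a representation of $U$, and $\Pi$ is its usual base change.

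As in \cite[\S3.1, \S8.1]{ps}, an algebraic vector $\varphi\in\pi_f^K$ gives a harmonic $(1,1)$-form $\omega_\varphi$, and $W(\pi)\in\C^\times/\Qbar^\times$ is the Whittaker period. For a fixed algebraic $\varphi\neq0$, the Archimedean regulator of $\xi=\sum_i(C_i,f_i)$ is
\[r_\infty(\xi)=\langle\xi,\omega_\varphi\rangle=\sum_i\int_{C_i}\log|f_i|\,\omega_\varphi.\]
The Archimedean zeta integral of \cite[\S3.5]{ps} has the form $I_\infty(s)=c_\infty D^{3s/2}\Gamma_\C(s)\Gamma_\C(s+1)^2$, with an explicit $c_\infty\ne0$. We put
\[\Omega(\pi)=W(\pi)\cdot\mathrm{Res}_{s=0}I_\infty(s).\]

We use the following facts from \cite{rog}, \cite[pp.\ 291--293]{pms} and \cite[\S2.2]{br}. The multiplicity space $M_\ell$ of $\pi_f^\vee$ in $H^2(X_\Qbar,\Qbar_\ell)$ is an irreducible three-dimensional representation of $G_E$, with Hodge types $(2,0),(1,1),(0,2)$. The part of $H^2$ with the spherical Hecke eigenvalues of $\pi^\vee$ is a direct sum of copies of $M_\ell$, and these eigenvalues do not occur in $H^1$. If $\pi$ descends, then $\rho=M_\ell(1)$ satisfies $\rho^c\cong\rho^\vee$. It is attached to $\Pi$ or to $\Pi^\vee$ according to conventions, and the choice will not matter.

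\subsection{Non-Archimedean regulators}

Suppose that $\pi$ descends, that $p$ is odd and inert, and that $K=K^pG(\Z_p)$. The Satake parameter of $\Pi_p$ has the form $(\alpha_p,1,\alpha_p^{-1})$, and $p$ is admissible exactly when $\alpha_p\ne1$.

The surface $X$ has good reduction $X_p$, and there is a boundary map $\partial_p:\HM(X,\Q(2))\to\CH_1(X_p)_\Q$. Let $V'$ be the positive definite Hermitian space that differs from $V$ exactly at $p$ and $\infty$. Since $\pi$ is stable, $\U(V')$ has an automorphic representation $\pi'$ that is trivial at infinity and has $\pi'_f\cong\pi_f$ \cite[\S14.6]{rog}. A vector $f\in\pi'$ of level $K$ is a function on the set of supersingular curves $C$ of $X_p\otimes\overline\F_p$; see Section \ref{subsec:ss}. We fix a nonzero algebraic-valued $f$ and put
\[\omega_f=\sum_Cf(C)\,C,\qquad r_p(\xi)=(\partial_p\xi\cdot\omega_f)\log p.\]

Integrality is always meant in the sense of \cite{scholl1}. It is preserved by correspondences and can be tested after a finite extension. On a regular proper model it means that the boundary vanishes.

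\subsection{Main theorems}\label{subsec:main}

Put $E_\pi=E$ if $\pi$ descends. Otherwise let $E_\pi$ be the field of definition of the classes of \cite{ps}, a finite abelian extension of $E$. The symbol $\eqalg$ means that both sides are nonzero and have algebraic ratio.

\begin{mthm}[Archimedean class]\label{mthm:arch}
There is a class $\xi_\infty\in\HM(X_{/E_\pi},\Qbar(2))$, integral at every finite place, with $r_\infty(\xi_\infty)\eqalg\Omega(\pi)L'(\Pi,0)$.
\end{mthm}

The next theorem is the central one.

\begin{mthm}[Supersingular classes]\label{mthm:ss}
For every admissible prime $p$ there is a class $\xi_p\in\HM(X,\Qbar(2))$ that is integral at every finite place other than $p$ and has $r_p(\xi_p)\ne0$.
\end{mthm}

\begin{coro}[Class number formula, $S$-integral form]\label{coro:cnf}
For every finite set $S$ of admissible primes,
\[\det\big(r_v(\xi_w)\big)_{v,w\in S\cup\{\infty\}}\eqalg\Omega(\pi)\cdot\lim_{s\to0}s^{-1-\#S}L^S(\Pi,s).\]
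\end{coro}

We write $H^1_{f,S}$ for the group of classes that satisfy the Bloch--Kato condition outside $S$.

\begin{mthm}[Rank]\label{mthm:rank}
Suppose that $\pi$ descends and $\Pi\not\cong\Pi^\vee$. Let $\ell\ge5$ be a prime with $\ell\nmid D$ and $K=K^\ell G(\Z_\ell)$. Then $H^1_f(E,M_\ell(1))=0$. For every finite set $S\not\ni\ell$ of admissible primes,
\[\dim H^1_{f,S}(E,M_\ell(2))=1+\#S=\mathrm{ord}_{s=0}L^S(\Pi,s).\]
Under a suitable projection $H^2\to M_\ell$, the classes $\xi_p$ with $p\in S$ give a basis of $H^1_{f,S}/H^1_f$.
\end{mthm}

\begin{remark}
The full conjecture allows any $S$ and any central character, and we fall short of it. We do not treat Euler factors with a pole at $0$ at non-admissible primes. For many of these, the required divisors on $X_p$ are only predicted by the Tate conjecture. We also do not prove that the $\ell$-adic realization of $\xi_\infty$ is nonzero. As in \cite{ps}, we do not compare $\Omega(\pi)$ with Beilinson's rational structure.
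\end{remark}

\subsection{Overview of proof}

\subsubsection{The Archimedean class} When $\pi$ descends, we show that the level one Eisenstein series suffices in the Rankin--Selberg integral. Its limit formula involves $\Delta$, which is a unit on the total space of the Hodge bundle minus its zero section. We form a class there and bring it down to $X$ with a Hecke operator.

\subsubsection{The supersingular classes} We need a supersingular cycle that is rationally trivial on a model over the whole ring of integers. The special $1$-cycles on this model are the coefficients of a Hermitian modular form of level prime to $p$. A certain combination of its translates has only supersingular coefficients, and equals a theta series attached to $V'$. On the other hand, cuspidal theta series attached to $V'$ are orthogonal to all translates of forms of level prime to $p$. Taking a Petersson product gives the desired relation. It is non-trivial because $L(\Pi,1)\ne0$.

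\section{Integral higher Chow classes}\label{sec:integral}

The goal of this section is Proposition \ref{prop:criterion}. It turns a class on an open variety into a class on $X$ and controls its integrality.

\subsection{Lattices and integral models}\label{subsec:models}

We view Hermitian spaces as quadratic spaces over $\Q$, with $Q(x)=\langle x,x\rangle$ and $[x,y]=\tr\langle x,y\rangle$. Dual lattices are taken with respect to $[\cdot,\cdot]$. Fix $N\ge3$ and put $L_0=\cO_E^3$ and $L=NL_0$. Let $K(N)$ be the group of $g\in G(\widehat\Z)$ such that $\eta(g)\equiv1\pmod N$ and $g/\eta(g)$ acts trivially on $L^\vee/L$. These groups are neat and cofinal. In Sections \ref{sec:integral}--\ref{sec:ss} the level is $K(N)$.

The space $-V$ has signature $(1,2)$, so its determinant is positive. Hence there is a positive definite Hermitian lattice $\Lambda$ of rank $3$ with $\Lambda\otimes\widehat\Z\cong(L,-Q)\otimes\widehat\Z$. Gluing $L$ to $\Lambda$ along $L^\vee/L\cong\Lambda^\vee/\Lambda$ gives an $\cO_E$-lattice $L^\sharp$ that is even unimodular of signature $(10,2)$. Let $\cS$ be the smooth integral model over $\Z$ of the Shimura variety of $\GSpin(L^\sharp)$, and let $A^{\mathrm{KS}}$ be its Kuga--Satake abelian scheme \cite{aghm,hm1}.

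The preimage of $U$ in $\GSpin(V)$ is the group in \eqref{eqn:G}. It is enough to check this on a maximal torus, where it follows from $\GSpin(E)=E^\times$. We obtain a finite map $Y\to\cS_E$. The surface $Y$ also carries an abelian threefold $A$ with homology $L_0$, and a CM elliptic curve $A_0$ attached to $\eta$. Let $\cY$ be the normalization in $Y$ of the product of $\cS$ with the moduli stack of the polarized variety $A$. At primes not dividing $2ND$, it is the smooth canonical model \cite{kisin}, and so it represents the usual moduli problem.

\begin{prop}\label{prop:model}
There are a finite Galois extension $k/E$ and a regular flat $\cO_k$-scheme $\tY$, proper over $\cY$ and with generic fiber $Y_k$, with the following properties.
\begin{enumerate}
\item Away from $2ND$ we have $\tY=\cY\otimes\cO_k$.
\item At each finite place of $k$, the scheme $\tY$ is open in a regular proper model $\cX$ of $X_k$. The complement is a disjoint union of elliptic schemes, and $A$ extends to a semi-abelian scheme on $\cX$.
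\end{enumerate}
\end{prop}

\begin{proof}
At each prime, Zarhin's trick shows that $\cY$ is the normalization in $Y$ of a Siegel moduli space with good reduction. By \cite[Theorems 1 and 4.1.5]{mp}, which allow any level, it has a normal toroidal compactification carrying a semi-abelian extension of $A$. The completion along a boundary stratum is the completion of a line bundle along its zero section. The stratum is the normalization, in a boundary curve of $X$, of a torsor under an abelian scheme.

Choose $k$ so that the boundary curves become elliptic curves with good reduction everywhere. The map from such a curve to the torsor is a translate of a nonzero homomorphism, so it extends to a finite map from the N\'eron model. Thus, after base change to $\cO_k$ and normalization, the strata are elliptic schemes and the compactification is smooth along them. By \cite{cp}, the normalization of $\cY\otimes\cO_k$ has a resolution $\tY$ that is an isomorphism over the regular locus. It therefore glues to a neighborhood of the boundary.
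\end{proof}

Put $\cL=(\det\omega_A)^{\otimes12}$. Let $\mathrm{pr}:P\to Y$ be the $\mathbf G_m$-torsor on which sections of $\cL$ become homogeneous functions of degree one, and let $\cP\to\tY$ be its model. Hecke correspondences act on $P$ through the isogenies that define them. They also extend to finite correspondences on $X$.

\subsection{Hecke operators}

\begin{lemma}\label{lem:t}
Outside any finite set of primes, there is a spherical Hecke operator $t$ with rational coefficients that annihilates $\Pic(X_\Qbar)_\Q$ and $\Pic(\partial X_\Qbar)_\Q$, and has nonzero eigenvalues on $\pi$ and $\pi^\vee$.
\end{lemma}

Here $\Pic(\partial X)_\Q$ is viewed as motivic cohomology of $X$ with supports in $\partial X$.

\begin{proof}
It suffices to annihilate $H^1(X)$, $\NS(X_\Qbar)_\Q$, $H^3_{\partial X}(X)$ and $H^4_{\partial X}(X)$, and then to square the operator. So we must check that the eigenvalues of $\pi$ and $\pi^\vee$ do not occur in these spaces. For $H^1$ this was recalled in Section \ref{subsec:setup}. For $\NS$ it holds because $M_\ell(1)$ is irreducible with infinite image. The last two spaces are quotients of the cohomology of punctured neighborhoods of the cusps, which is induced from Hecke characters of the Borel subgroup. Since $\Pi$ is cuspidal, the classification theorem of Jacquet and Shalika excludes these eigenvalues.
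\end{proof}

In particular, $\omega_\varphi$ has integral zero over every algebraic curve. Now consider the localization and Gysin sequences
\[\HM(X,\Q(2))\to\HM(Y,\Q(2))\to\Pic(\partial X)_\Q,\qquad\HM(Y,\Q(2))\to\HM(P,\Q(2))\to\Pic(Y)_\Q.\]
They show that for $c\in\HM(P,\Q(2))$, the class $t^2c$ is the pullback of a class $\xi'$ on $X$. Units on $Y$ and on $\partial X$ are locally constant. So the kernel of the pullback from $X$ to $P$ consists of sums of products of divisors with constants, and $t$ annihilates it. The class
\[\kappa_t(c)=t\xi'\in\HM(X,\Q(2))\]
is therefore well defined, and it pulls back to $t^3c$. The same construction works over any extension of $E$.

\subsection{A criterion for integrality}

Let $w$ be a finite place of $k$ and let $\ell$ be prime to $w$. Let $\cO$ be the strict henselization at $w$, with fraction field $k^{\mathrm{ur}}$ and inertia group $I$.

\begin{defin}
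A motivic class on $Y_k$ (resp.\ $P_k$) \emph{extends at $w$} if its $\ell$-adic class over $k^{\mathrm{ur}}$ comes from $H^3(\tY_\cO,\Q_\ell(2))$ (resp.\ $H^3(\cP_\cO,\Q_\ell(2))$).
\end{defin}

By absolute purity, the generic fiber of a higher Chow cycle on the model extends at $w$.

\begin{lemma}\label{lem:stable}
The classes on $Y_k$ that extend at $w$ are stable under all Hecke operators. Those on $P_k$ are stable under the Hecke operators prime to $w$.
\end{lemma}

\begin{proof}
Normalize $\tY\times\tY$ in the Hecke correspondence. The result is proper over each factor by the valuative criterion, because good reduction is an isogeny invariant. Resolve it by \cite{cp}. Pullback and trace along the two projections then extend the correspondence to the cohomology of $\tY_\cO$. If the isogeny is prime to $w$, it identifies the two pullbacks of $\cL$ over $\cO$, and the argument applies to $\cP$.
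\end{proof}

\begin{prop}\label{prop:criterion}
If $t^3c$ extends at $w$, then $\xi=\kappa_t(c)$ is integral at $w$.
\end{prop}

\begin{proof}
We omit Tate twists, and denote special fibers by a subscript $s$.

\emph{Step 1: it suffices to show that $\xi$ vanishes in $H^1(I,H^2(X_\Qbar))$.} For this reduction we may pass to an alteration with a strictly semistable model, whose special fiber has components $B_i$. By \cite[Corollary 2.4]{scholl2}, the reduction is valid if the local invariant cycle theorem holds and $\CH_1(\bigcup B_i)\otimes\Q_\ell$ injects into $H_2(\bigcup B_i)$. The first condition holds for surfaces by \cite{rz}.

For the second, $\Pic(B_i)\otimes\Q_\ell$ injects into $H_2(B_i)$ because the residue field is finite. The Mayer--Vietoris spectral sequence shows that the kernel of $\bigoplus H_2(B_i)\to H_2(\bigcup B_i)$ is spanned by the differences of the two copies of each double curve. These differences vanish in $\CH_1(\bigcup B_i)$.

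Let $H^2_{\mathrm{tr}}$ be the orthogonal complement of $\NS$. Since $\xi$ is in the image of $t$, its class lies in $H^1(I,H^2_{\mathrm{tr}})$, which is dual to $(H^2_{\mathrm{tr}})^I$. We must show that it pairs to zero with each $\alpha\in(H^2_{\mathrm{tr}})^I$. We work on one connected component of $\cX_\cO$.

\emph{Step 2: the class $\alpha$ has a lift $\tilde\alpha\in H^2(\cX_\cO)=H^2(\cX_s)$ with $\tilde\alpha\cup c_1(\cL)=0$.} Some lift exists, by the local invariant cycle theorem on a semistable alteration and the trace map. Write $\cX_s=\sum m_i\cD_i$. We may add multiples of the classes of the $\cD_j$ to the lift. So it suffices to show that the vector $a_i=\tilde\alpha\cdot\cL\cdot\cD_i$ is orthogonal to the kernel of the symmetric matrix $(\cL\cdot\cD_i\cdot\cD_j)$.

A power of $\cL$ is globally generated \cite[V.2.1]{fc}. It defines a birational contraction of $\cX_\cO$ onto a normal projective scheme $\cX^*$. If $\cD_i$ is contracted to a point, then $a_i$ and the $i$th row of the matrix vanish. Join two of the remaining components when they meet in a curve that is not contracted, that is, when $\cL\cdot\cD_i\cdot\cD_j>0$.

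This graph is connected. Indeed, $\cX^*_s$ is connected in dimension one, by Grothendieck's connectedness theorem. Also, the fiber over the generic point of any curve in $\cX^*_s$ is connected, by Zariski's theorem. Zariski's lemma now shows that on the remaining components the kernel is spanned by $(m_i)$. Finally, $\sum m_ia_i=\alpha\cdot\cL=0$.

\emph{Step 3: the pairing vanishes.} The boundary of $\cX_\cO$ is smooth and proper, and $\alpha$ vanishes on its generic fiber. So $\tilde\alpha$ comes from $H^2_c(\tY_s)$. Its product with $c_1(\cL)$ is zero in $H^4_c(\tY_s)=H^4(\cX_s)$. By the Gysin sequence, $\tilde\alpha=\mathrm{pr}_!\beta$ for some $\beta\in H^4_c(\cP_s)=H^4_c(\cP_\cO)$, where supports are proper over $\cO$.

Let $\tilde c\in H^3(\cP_\cO)$ extend $t^3c$. Then $\tilde c\cup\beta$ lies in $H^7_c(\cP_s)$, which is zero since $\dim\cP_s=3$. Restrict to $k^{\mathrm{ur}}$ and apply the projection formula. We get $\xi\cup\tilde\alpha=0$ in $H^5(X_{k^{\mathrm{ur}}})=H^1(I,H^4(X_\Qbar))$, as required.
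\end{proof}

\section{Rankin--Selberg method and Kronecker limit formula}\label{sec:arch}

In this section we construct the Archimedean class at some level $K(N)$.

\subsection{The global integral}

Let $H\subseteq G$ be the group of pairs $(g,z)\in\GL_2\times\mathrm{Res}^E_\Q\mathbf G_m$ with $\det g=z\bar z$, and let $C_H\to Y$ be its Shimura curve. Put $\nu=(1,\omega_\pi|_Z^{-1})$. For a Schwartz function $\Phi$ on $\A_f^2$, let $I(\Phi,\varphi,\nu,s)$ be the integral of \cite[\S3.2]{ps}. It is a nonzero rational multiple of $\int_{C_H}E(\Phi,\nu,s)\,\omega_\varphi$. It is holomorphic at $s=0$, since the residue of the Eisenstein series is locally constant. Let $\Phi^0$ be the characteristic function of $\widehat\Z^2$.

\begin{lemma}\label{lem:rs}
There are algebraic $\Phi$ and $\varphi$ with $I(\Phi,\varphi,\nu,0)\eqalg\Omega(\pi)L'(\Pi,0)$. If $\pi$ descends, we may take $\Phi=\Phi^0$.
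\end{lemma}

\begin{proof}
The functional equation gives $I(\Phi,\varphi,\nu,0)=I(\widehat\Phi,\varphi,\widehat\nu,1)$, where $\widehat\nu$ is $\nu$ with its entries exchanged. The second integral is an Euler product representing $L(\Pi^\vee,s)$ \cite[Proposition 3.11]{ps}. By \cite[Proposition 7.1 and Lemma 7.4]{ps}, we can choose algebraic data for which the local integrals at the bad primes are nonzero algebraic constants. The Euler factors of $\Pi^\vee$ at $s=1$ are nonzero algebraic numbers, and $L(\Pi^\vee,1)\ne0$ by the theorem of Jacquet and Shalika. Thus
\[I(\Phi,\varphi,\nu,0)\eqalg W(\pi)I_\infty(1)L(\Pi^\vee,1)\eqalg\Omega(\pi)L'(\Pi,0).\]
The last step is the functional equation of $L(\Pi,s)$, whose $\Gamma$-factor is $\Gamma_\C(s)\Gamma_\C(s+1)^2$.

Suppose that $\pi$ descends. The value at $0$ is an $H(\A_f)$-invariant bilinear form in $(\Phi,\varphi)$, and $Z(\A_f)$ fixes $\varphi$. We may therefore average $\Phi$ over $\widehat\Z^\times$. By M\"obius inversion, $\Phi$ then becomes a combination of characteristic functions of lattices.

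The group $H(\Q_q)$ acts transitively on the lattices in $\Q_q^2$ unless $q$ is inert, when there are two orbits. For a lattice $B$ we have $\sum_{B'}1_{B'}=1_B+q1_{qB}$, where $B'$ runs over the sublattices of index $q$. Since $1_{qB}$ and $1_B$ give the same value, we can move to the orbit of $\Z_q^2$. So we may assume that $\Phi=\sum c_ih_i\Phi^0$ with $h_i\in H(\A_f)$. Now replace $(\Phi,\varphi)$ by $(\Phi^0,\sum c_ih_i^{-1}\varphi)$.
\end{proof}

\subsection{Construction of the class}

\begin{prop}\label{prop:arch}
For the data of Lemma \ref{lem:rs} and suitable $N$, there is an everywhere integral class $\xi\in\HM(X_{/E_\pi},\Qbar(2))$ with $\langle\xi,\omega_\varphi\rangle\eqalg I(\Phi,\varphi,\nu,0)$.
\end{prop}

\begin{proof}
Write $\omega=\omega_\varphi$. On $C_H$ we have $A\cong\mathcal E^2\times A_0$, where $\mathcal E$ is the universal elliptic curve. Both factors extend over the normalization $\mathcal C$ of $\tY$ in $C_{H,k}$. We first define a class $c$ on $P$.

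Suppose that $\pi$ does not descend. Then $E(\Phi,\nu,0)=\log|u|$ for a $\Qbar$-linear combination $u$ of Siegel units $g_b$ \cite[Corollary 5.6]{ps}. The coefficient of $g_b$ transforms by a non-trivial character under $b\mapsto ab$ with $a\in\widehat\Z^\times$. So $u$ is a combination of the quotients $g_{ab}/g_b$. These are units over $\Z[j]$ \cite[Ch.\ 2, \S2]{kl}, and hence on $\mathcal C$. Let $c$ be the pullback of $(C_H,u)$.

Suppose that $\pi$ descends. Then $\Delta_H=\Delta(\mathcal E)^2\Delta(A_0)$ is a nowhere vanishing section of $\cL$ on $\mathcal C$. Let $c=(P|_{C_H},\Delta_H)$.

In both cases $c$ extends at every finite place. Choose $t$ and $t'$ as in Lemma \ref{lem:t}, supported at disjoint sets of primes. The classes $t'^3\kappa_t(c)$ and $t^3\kappa_{t'}(c)$ have the same pullback to $P$, so we may define
\[\xi=tt'^3\kappa_t(c)=t^4\kappa_{t'}(c).\]
Each place is prime to $t$ or to $t'$. Lemma \ref{lem:stable} and Proposition \ref{prop:criterion} show that $\xi$ is integral everywhere.

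It remains to compute the regulator. Since $\omega$ decreases rapidly at the cusps, the formula for $\langle\cdot,\omega\rangle$ converges for cycles on $Y$, and it vanishes on tame symbols by Stokes' theorem. Each of $t$ and $t'$ multiplies it by a nonzero algebraic number. This settles the case where $\pi$ does not descend.

If $\pi$ descends, write $tc=\sum n_i(P|_{C_i},\Delta_i)$. By the choice of $t$, we have $\sum n_iC_i=\dv F$ on $Y$, where $F$ is a rational power of a rational function. Let $\Psi$ be a general rational section of $\cL$. Modulo the tame symbol of $\{F,\Psi\}$ on $P$, the class $tc$ is the pullback of
\[c'=\sum n_i(C_i,\Delta_i/\Psi)+(\dv\Psi,F).\]
Give $\cL$ the Petersson metric. The Poincar\'e--Lelong formula yields
\[\int_{\dv\Psi}\log|F|\,\omega-\int_{\dv F}\log\|\Psi\|\,\omega=\int_Y\log|F|\,c_1(\cL)\wedge\omega.\]
The form $c_1(\cL)$ is the invariant K\"ahler form, and $\omega$ is primitive at every point because its $K_\infty$-type is non-trivial. So the right side is zero, and $\langle c',\omega\rangle=\sum n_i\int_{C_i}\log\|\Delta_i\|\,\omega$.

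Isogenies scale the metric by constants, and constants integrate to zero against $\omega$. Hence this sum is a nonzero algebraic multiple of $\int_{C_H}\log\|\Delta(\mathcal E)\|\,\omega$. By the Kronecker limit formula \cite[Lemma 5.7]{ps}, the latter is a nonzero rational multiple of $I(\Phi^0,\varphi,\nu,0)$. Finally, $\kappa_t(c)|_Y$ differs from $t^2c'$ by products of divisors with constants, and these pair to zero with $\omega$.
\end{proof}

\section{Special cycles}\label{sec:special}

The goal of this section is Theorem \ref{thm:modular}, which gives relations among $1$-cycles on $\tY$. It is essential that no prime is inverted, since this is what makes our classes integral at the bad primes.

\subsection{Special endomorphisms}

We recall some facts from \cite[\S4]{aghm} and \cite[\S6]{hm1}. The lattice $L^\sharp$ acts on its Clifford algebra by left multiplication. This defines a subsheaf $\mathbf V$ of the endomorphisms of each realization of $A^{\mathrm{KS}}$. For a connected $\cS$-scheme $B$, let $\cV(B)$ be the group of endomorphisms of $A^{\mathrm{KS}}_B$ whose realizations lie in $\mathbf V$. It is a positive definite lattice under $Q(x)=x\circ x$.

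For $m>0$, the functor of $x\in\cV(B)$ with $Q(x)=m$ is represented by a finite unramified map $\cZ(m)\to\cS$. \'Etale locally, $\cZ(m)$ is a disjoint union of Cartier divisors $\cZ(x)$. Let $\cW=\mathrm{Fil}^1\mathbf V_{\mathrm{dR}}$ be the tautological line bundle. Let $B_0\subseteq B$ be defined by a square-zero ideal $J$. The de Rham realization of $x\in\cV(B_0)$ extends canonically to $B$, and pairing with it gives a map
\[\ob_x:\cW|_{B_0}\to J.\]
This map is additive in $x$, and it vanishes exactly when $x$ extends to $B$. It identifies the conormal bundle of $\cZ(x)$ with $\cW$.

Since $G$ fixes $\Lambda$, and endomorphisms of abelian schemes extend over a normal base \cite[I.2.7]{fc}, we have $\Lambda\subseteq\cV(B)$ for every $B$ over $\cY$.

\begin{lemma}\label{lem:oe}
For $B$ over $\cY$, the group $\cV(B)$ is functorially a Hermitian $\cO_E$-lattice containing $\Lambda$. There is a homomorphism $\iota:\cO_E\to\cO_\cY$ with $\ob_{ax}=\iota(a)\ob_x$ for $a\in\cO_E$.
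\end{lemma}

\begin{proof}
Let $R$ be the commutant of $G$ in the Clifford algebra of $L^\sharp$. We claim that each $a\in\cO_E$ acts on $L^\sharp$ as $x\mapsto\sum b_ixb_i'$ with $b_i,b_i'\in R$. This may be checked at each prime, after a faithfully flat extension.

If $a$ has trace zero, then $[ax,x]=0$. By unimodularity, $ax=bx-xb$ for an integral combination $b$ of products of two vectors. For $g\in G$, the element $gbg^{-1}-b$ is a scalar of trace zero, so $b\in R$. Such elements $a$ generate the ring $\cO_E$ except at $2$ when $D$ is odd. In that case, $L^\sharp$ splits over $\cO_E\otimes\Z_2$ into dual isotropic eigenspaces $W\oplus W^*$, and the Clifford algebra is $\End(\wedge W)$. The projectors $e_i$ onto $\wedge^iW$ commute with $G$, and the two components of $x$ are $\sum_ie_{i\pm1}xe_i$. This proves the claim.

The ring $R$ acts on $A^{\mathrm{KS}}$ over $\cY$, and we define $ax=\sum b_ixb_i'$. This operator preserves each realization of $\mathbf V$, and defines a Hermitian $\cO_E$-action there. Indeed, this holds in characteristic zero, and $\cY$ is flat. For the crystalline realization at a point, lift the point and use the comparison theorem. Finally, $\cO_E$ acts on $\cW$ by a character, again by flatness. Since $[ax,y]=[x,\bar ay]$, the last assertion follows.
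\end{proof}

\subsection{Jacobi forms}

Let $B\to\cS$ be a normal integral scheme or stack of finite type over $\Z$. Let $\Lambda_0\subseteq\cV(B)$ be a sublattice of even rank. For $m>0$ and $r\in\Lambda_0^\vee$, consider the open and closed part of $\cZ(m)_B$ on which the projection of $x$ to $\Lambda_0\otimes\Q$ is $r$. Locally, form the tensor product of the bundles $\cO(\cZ(x))|_B$ over these $x$. The products glue to a class $Z_B(m,r)\in\Pic(B)$ that commutes with base change. Put $Z_B(0,0)=\cW^{-1}$, and $Z_B(0,r)=0$ for $r\neq0$.

Adding an element of $\Lambda_0$ to $x$ changes neither its locus in $B$ nor its obstruction. A branch $\cZ(x)$ that contains $B$ contributes $\cW^{-1}$. So $Z_B(m,r)$ depends only on $m-Q(r)$ and on $r$ modulo $\Lambda_0$. With $e(\cdot)$ the usual exponential, we may thus write
\begin{equation}\label{eqn:jacobi}
\sum_{m,r}Z_B(m,r)\,e(m\tau+[r,z])=\sum_{\mu\in\Lambda_0^\vee/\Lambda_0}h_\mu(\tau)\,\theta_{\Lambda_0,\mu}(\tau,z).
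\end{equation}
We call a series with coefficients in a vector space modular if its image under every linear functional is modular. Equivalently, its coefficients satisfy every linear relation that holds for all modular forms of the given weight and type.

\begin{prop}\label{prop:jacobi}
With coefficients in $\CH^1(B)_\C$, the series \eqref{eqn:jacobi} is a holomorphic Jacobi form of weight $6$ and index $\Lambda_0$ for $\SL_2(\Z)$.
\end{prop}

\begin{proof}
We must show that $h=(h_\mu)$ is modular for the dual of the Weil representation of $\Lambda_0$.

\emph{Step 1: modularity on $B[1/q]$, for any prime $q\nmid2\,\mathrm{disc}\,\Lambda_0$.} We use \cite[Theorem B]{hm1} for the lattices $q^jL^\sharp$. It says that on the cover of $\cS[1/q]$ of sufficiently deep level at $q$, the special divisors weighted by a Schwartz function on $L^\sharp\otimes\Q_q$ generate a modular form with values in the Picard group. The group $\SL_2(\Z)$ acts through the Weil representation on the Schwartz function.

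The lattice $\Lambda_0\otimes\Z_q$ is an orthogonal direct summand of the $q$-adic realization of $\mathbf V$. Take the product of a Schwartz function $\phi$ on $\Lambda_0\otimes\Q_q$ with the characteristic function of the complement. Pull the resulting series back to a finite \'etale cover of $B[1/q]$; pullback to such a cover is injective on $\CH^1_\C$. Translating $x$ by $\Lambda_0[1/q]$ as above, we find that the pullback is
\[g_\phi=\sum_\mu h_\mu\theta_{\mu,\phi},\qquad\theta_{\mu,\phi}(\tau)=\sum_{r\in\mu+\Lambda_0[1/q]}\phi(r)\,e(Q(r)\tau).\]

Fix $\tau_0$. As $\phi$ varies, the vectors $(\theta_{\mu,\phi}(\tau_0))_\mu$ include nonzero multiples of $(\theta_{\Lambda_0,\mu}(\tau_0,z))_\mu$ for all $z\in\Lambda_0[1/q]\tau_0+\Lambda_0[1/q]$. These $z$ are dense, and the theta functions are linearly independent in $z$. So the vectors span.

Apply a linear functional. Cramer's rule then writes $h$ as a quotient of holomorphic functions whose denominator is nonzero at $\tau_0$. Different choices give the same quotient, since they agree as formal series. So $h$ is holomorphic. Comparing the transformation laws of $g_\phi$ and $\theta_{\mu,\phi}$ gives that of $h$.

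This finishes the proof if $B$ has positive characteristic.

\emph{Step 2: the case where $B$ is flat and all units on $B_\Q$ are constant.} Let $R$ be a combination of coefficients of $h$ that should vanish, represented by a divisor. Apply Step 1 with two primes $q$ and $q'$. We get
\[R=\dv f+R_q=\dv f'+R_{q'},\]
where $R_q$ and $R_{q'}$ are supported over $q$ and $q'$, and functions are tensored with $\C$. Then $f/f'$ lies in the field of constants $k'$. So $R_q$ is the pullback of a divisor on $\mathrm{Spec}\,\cO_{k'}$. Since the class group of $k'$ is finite, $R=0$ in $\CH^1(B)_\C$.

\emph{Step 3: the general case.} Let $\Gamma$ be $E_8^3$ or the Leech lattice, and map $\cS$ to the model for $L^\sharp\oplus\Gamma$. This replaces $\cV(B)$ by $\cV(B)\oplus\Gamma$, and so replaces $h$ by $h\theta_\Gamma$. Steps 1 and 2 apply equally to the larger model.

Over the larger model, consider the moduli space of isometric embeddings $\Lambda_0\to\cV$. A finite cover of $B$ maps to the normalization $B'$ of one of its components. If $B'$ is flat, then $B'_\Q$ is a component of an orthogonal Shimura variety of dimension at least $3$, so its units are constant by Koecher's principle. Thus $h\theta_\Gamma$ is modular on $B'$ in all cases. As $B'$ is normal, this holds in $\Pic(B')_\C$, and it passes to $B$. The two series $\theta_\Gamma$ differ by $720\Delta$. Hence $h\Delta$ is modular, and so is $h$.
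\end{proof}

\subsection{Modularity}

For $B$ over $\cY$, write $x\in\cV(B)$ as $x^\flat+\lambda$, with $\lambda\in\Lambda^\vee$ and $x^\flat\perp\Lambda$. Let $g\in\{1,2\}$. Let $T$ be a positive semidefinite Hermitian $g\times g$ matrix over $E$, and let $\lambda\in(\Lambda^\vee)^g$ lift $\mu\in(\Lambda^\vee/\Lambda)^g$. Let $\cZ(T,\mu)\to\cY$ be the finite unramified scheme of tuples $x\in\cV^g$ such that $x$ projects to $\lambda$ and $x^\flat$ has Gram matrix $T$.

Pull this scheme back to $\tY$. The maps $\ob_{x_i}$ give a surjection from $\cW^{\oplus g}$ onto its conormal sheaf. So they embed its normal cone in the vector bundle $(\cW^{-1})^{\oplus g}$. Intersecting the cone with the zero section gives a \emph{virtual class} of dimension $3-g$; see \cite[Chs.\ 6 and 20]{fulton} and, for unramified maps, \cite{vistoli}. The class does not depend on $\lambda$, because elements of $\Lambda$ are unobstructed. Let $Z(T,\mu)\in\CH_{3-g}(\tY)_\Q$ be its image.

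We take $g=2$ and put
\[\mathcal G_\mu(\tau)=\sum_TZ(T,\mu)\,e(\tr T\tau).\]
The degree two theta series $(\theta_{\Lambda,\mu})_\mu$ form a Hermitian modular form of weight $3$ for $\SU(2,2)(\Z)$. Its type $\varrho_\Lambda$ is a Weil representation, whose level involves only primes dividing $2ND$.

\begin{theorem}\label{thm:modular}
The series $(\mathcal G_\mu)_\mu$ is a Hermitian modular form of weight $3$ and type $\varrho_\Lambda^\vee$, with coefficients in $\CH_1(\tY)_\C$.
\end{theorem}

\begin{proof}
We use \cite[Theorem B]{raum}, which says the following. Fix a weight and a type with finite image. Suppose that a formal series indexed by $T\ge0$ transforms correctly under the Siegel parabolic subgroup of $\SU(2,2)(\Z)$, and that its Fourier--Jacobi coefficients are holomorphic Jacobi forms. Then the series is a modular form. The Jacobi group is generated by $\SL_2(\Z)$ and elements of the Siegel parabolic, so there are two things to check.

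\emph{The Siegel parabolic.} The class $Z(T,\mu)$ vanishes unless the sum of $T$ and the Gram matrix of $\lambda$ defines a $\Z$-valued Hermitian form. This gives the law for translations. For $u\in\GL_2(\cO_E)$, put $T[u]={}^t\bar uTu$. The map $x\mapsto xu$ identifies $\cZ(T,\mu)$ with $\cZ(T[u],\mu u)$. By Lemma \ref{lem:oe}, the two embeddings of the normal cone differ by an automorphism of $(\cW^{-1})^{\oplus2}$. So $Z(T[u],\mu u)=Z(T,\mu)$, which is the law for the Levi subgroup.

\emph{The Fourier--Jacobi coefficients.} Fix $T_{22}$ and $\mu_2$, and choose nonzero lifts $\lambda_i$. Then $m_i=Q(x_i)$ is positive, and $\cZ(T,\mu)$ is open and closed in the pullback of $\cZ(m_1)\times_\cS\cZ(m_2)$. Its virtual class is the corresponding part of the refined product of $\cZ(m_1)$, $\cZ(m_2)$ and $[\tY]$. This product may be computed one divisor at a time \cite[\S6.5]{fulton}.

Represent the virtual class of $\cZ(T_{22},\mu_2)$ by $\sum n_jB_j$, where the $B_j$ are normalizations of integral two-dimensional subschemes. They may be horizontal or vertical. On $B_j$, put $\Lambda_0=\Lambda+\cO_Ex_2$. Specifying $\lambda_1$ and $T_{12}$ is the same as specifying the projection $r$ of $x_1$ to $\Lambda_0\otimes\Q$. Therefore $Z(T,\mu)$ is the pushforward of $\sum_jn_jZ_{B_j}(m_1,r)$.

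Write $z=z'+z''$ according to $\Lambda_0\otimes\Q=(\Lambda\otimes\Q)\oplus Ex_2^\flat$. The pushforward of the corresponding sum of the series \eqref{eqn:jacobi} is
\[\sum_{\mu_1}\theta_{\Lambda,\mu_1}(\tau,z')\,f_{\mu_1}(\tau,z''),\]
where $f_{\mu_1}$ is the coefficient of index $T_{22}$ in $\mathcal G_{(\mu_1,\mu_2)}$. By Proposition \ref{prop:jacobi}, this is a Jacobi form of weight $6$. The functions $\theta_{\Lambda,\mu_1}$ have weight $3$ and are linearly independent in $z'$. So the $f_{\mu_1}$ converge, and they transform under $\SL_2(\Z)$ with weight $3$ and the dual type.
\end{proof}

\section{Supersingular curves}\label{sec:ss}

In this section $\pi$ descends, $p$ is admissible, and $p\nmid N$. We use Theorem \ref{thm:modular} to find a supersingular cycle that is rationally trivial on $\tY$.

\subsection{The supersingular locus}\label{subsec:ss}

Call a Hermitian matrix \emph{$p$-modular} if it is $p$ times a matrix that is invertible over $\cO_{E,p}$. We use the same word for a lattice with such a Gram matrix. The determinant of $V'_p$ has odd valuation, so $V'_p$ contains a $p$-modular lattice $L'$. Put $G'=\GU(V')$, and let $K'_p$ be the stabilizer of $L'$. We let $G'$ act on $V'$ through its quotient $\U(V')$, as in \eqref{eqn:G}. We recall three facts.

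\begin{enumerate}
\item[(a)] The supersingular locus of $\cY\otimes\overline\F_p$ is a proper curve, uniformized by a Rapoport--Zink space. On a connected component of that space, the irreducible curves are indexed by the $p$-modular lattices in $V'_p$. The set of supersingular curves is $G'(\Q)\backslash G'(\A_f)/K^pK'_p$ \cite{voll}.
\item[(b)] At a supersingular point, $\Hom_{\cO_E}(A_0,A)\otimes\Q=V'$. A vector of $V'_p$ is a homomorphism along the curve indexed by a lattice if and only if it lies in that lattice. The deformation locus of a nonzero homomorphism is a Cartier divisor \cite{kr1,kr2}.
\item[(c)] Two of the curves in the Rapoport--Zink space meet when their lattices are neighbors, and then they meet transversally in one point. Each curve has normal bundle of degree $1-p-2p^2$ \cite{voll}, \cite[\S3.2]{dsg}.
\end{enumerate}

The neighbor operator acts on the spherical vector of $\pi'_p$ by $p^2(\alpha_p+\alpha_p^{-1})+p-1$. So (c) gives
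\begin{equation}\label{eqn:intersect}
C\cdot\omega_f=p^2(\alpha_p+\alpha_p^{-1}-2)f(C).
\end{equation}

We next compare the two kinds of special cycles.

\begin{lemma}\label{lem:compare}
Let $y\in\cY(\overline\F_p)$. The orthogonal complement of $\Lambda$ in $\cV(y)\otimes\Z_{(p)}$ is identified with $\Hom_{\cO_E}(A_{0,y},A_y)\otimes\Z_{(p)}$. The identification respects Hermitian forms, prime-to-$p$ realizations and deformation loci.
\end{lemma}

\begin{proof}
Both groups embed isometrically in the stalk at $y$ of the local system attached to $V\otimes\A_f^p$. At a point of characteristic zero they have the same image, namely the Hodge classes in $L\otimes\Z_{(p)}$.

Let $x$ be a nonzero element of either group. Its deformation locus is defined by one equation. If $p$ divided this equation, an open subgroup of the geometric monodromy group of the special fiber would fix the $\ell$-adic realization of $x$. But $\cY$ has a smooth compactification with smooth boundary at $p$. So this monodromy group is the same as in characteristic zero, and it is Zariski dense in $\SU(V)$. The locus is therefore flat.

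It follows that $x$ lifts to characteristic zero, where it corresponds to an element of the other kind. Specializing that element shows that the two images agree. The two deformation loci are flat and have the same reduced generic fiber, so they are equal.
\end{proof}

\subsection{A vertical generating series}

Let $\phi_p$ be the characteristic function of the set of $x\in L'^2$ with $p$-modular Gram matrix. We identify $\mu\in(\Lambda^\vee/\Lambda)^2$ with the element of $(L^\vee/L)^2$ to which it is glued. Let $\phi_\mu$ be the product of $\phi_p$ with the characteristic function of $\mu+(L\otimes\widehat\Z^p)^2$. For a curve $C$ represented by $h\in G'(\A_f)$ and a Schwartz function $\phi$, put
\[\theta_C(\phi)=\sum_{x\in V'^2}\phi(h^{-1}x)\,e(\tr\langle x,x\rangle\tau).\]

Choose matrices $\gamma\in\GL_2(\cO_E[1/p])$ of determinant $1/p$ such that $\gamma\cO_E^2$ runs over the $p^2+1$ lattices containing $\cO_E^2$ with quotient $\F_{p^2}$. They act on the $\mu$, whose order is prime to $p$.

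\begin{prop}\label{prop:vertical}
For $p$-modular $T$, the class $Z(T,\mu)-\sum_\gamma Z(T[\gamma],\mu\gamma)$ is represented by the pullback of a supersingular cycle $s(T,\mu)$ on $\cY\otimes\F_{p^2}$. There is an integer $m_0>0$ such that
\[\Theta_\mu:=\sum_{T\ p\text{-modular}}s(T,\mu)\,e(\tr T\tau)=m_0\sum_C\theta_C(\phi_\mu)\cdot C.\]
\end{prop}

\begin{proof}
Choose the lift $\lambda$ of $\mu$ to be divisible by $p$. Then $x\mapsto x\gamma^{-1}$ defines a finite map
\[\coprod_\gamma\cZ(T[\gamma],\mu\gamma)\to\cZ(T,\mu).\]
We claim that it is an isomorphism over $\Z[1/p]$. There, divisibility of an endomorphism by $p$ is detected by its $p$-adic realization. The realization of $x^\flat$ spans a $p$-modular lattice of rank $2$ in a unimodular lattice of rank $3$. It is not saturated, because a nondegenerate Hermitian $3$-space over $\F_{p^2}$ has no totally isotropic plane. Its saturation is integral, so the quotient is exactly $\F_{p^2}$. Hence $x\gamma$ is integral for exactly one $\gamma$, which proves the claim.

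By Lemma \ref{lem:oe}, the virtual classes agree over $\Z[1/p]$. So their difference, taken in $\CH_1(\cZ(T,\mu)_\tY)$, is represented by a cycle in characteristic $p$. Over $\Z_{(p)}$, each of our schemes is locally an intersection of two flat divisors and has finite generic fiber. So it has dimension one, and its virtual class is its fundamental cycle. The difference is therefore the difference of the vertical parts of these cycles.

We compute it with Lemma \ref{lem:compare}. In characteristic $p$, two independent homomorphisms $A_0\to A$ force $A$ to be supersingular. A pair with unimodular Gram matrix lies in no $p$-modular lattice, so by (b) the schemes $\cZ(T[\gamma],\mu\gamma)$ have no vertical part.

A pair $x$ with $p$-modular Gram matrix lies in exactly one $p$-modular lattice. Indeed, its span must split off, and the line $x^\perp$ has a unique $p$-modular lattice. So the locus of $x$ contains exactly one vertical curve. The multiplicity $m_0$ of this curve is independent of $x$, since $\U(V'_p)$ acts transitively on the $p$-modular lattices of rank $2$. The formula now follows from (a).
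\end{proof}

The series $\sum_TZ(T[\gamma],\mu\gamma)e(\tr T\tau)$ is a multiple of a translate of $\mathcal G_{\mu\gamma}$ by a rational element of the Levi subgroup. Being $p$-modular is a congruence condition on $T$, so it can be imposed by a combination of rational unipotent translations. We conclude that, with coefficients in $\CH_1(\tY)_\C$,
\begin{equation}\label{eqn:span}
\Theta_\mu\in\mathrm{span}\{\mathcal G_{\mu'}|_3\delta:\mu'\in(\Lambda^\vee/\Lambda)^2,\ \delta\in\SU(2,2)(\Q)\}.
\end{equation}

\subsection{Local theory}

\begin{lemma}\label{lem:local}
The Weil representation on the Schwartz space of $V_p'^2$ has no nonzero vector fixed by $\SU(2,2)(\Z_p)$.
\end{lemma}

\begin{proof}
Let $\phi$ be a fixed vector. It is supported on pairs with integral Gram matrix. In each variable, it is a multiple of its own Fourier transform.

Fix $x_2$ with unit norm. The plane $x_2^\perp$ is anisotropic, so its vectors of integral norm form a lattice $B$, and $B\subsetneq B^\vee$. The function $\phi(\cdot,x_2)$ is supported on $\cO_{E,p}x_2\oplus B$, and so is its Fourier transform. It is therefore invariant under translation by $B^\vee$, which forces it to vanish.

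Thus $\phi$ is supported where $Q(x_2)\in p\Z_p$. In the second variable it is then fixed by $\left(\begin{smallmatrix}1&1/p\\0&1\end{smallmatrix}\right)$ as well as by $\SL_2(\Z_p)$. These generate $\SL_2(\Q_p)$, so $\phi$ is supported where $Q(x_2)=0$. This set has empty interior, and hence $\phi=0$.
\end{proof}

\subsection{Nonvanishing}

For $f\in\pi'$, let $\theta(\phi,f)$ be the theta lift of $f$ to $\U(2,2)$, viewed as a classical form of weight $3$. When $\phi$ and $f$ are fixed by $K^pK'_p$, it is a positive multiple of $\sum_Cf(C)\theta_C(\phi)$.

\begin{lemma}\label{lem:rallis}
There are a vector $f\in\pi'$ fixed by $K'_p$ and a Schwartz function $\phi^p$ away from $p$ such that $\theta(\phi_p\otimes\phi^p,f)$ is a nonzero cusp form.
\end{lemma}

\begin{proof}
If $\pi'$ lifted to a smaller group in the split Witt tower, then $\Pi$ would not be cuspidal. So the lift to $\U(2,2)$ is cuspidal, by the tower property. The Rallis inner product formula of \cite{gqt} expresses its squared norm as a nonzero constant times a partial $L$-value $L^\Sigma(\Pi,1)$ times the local doubling integrals at the places of $\Sigma$. The $L$-value is nonzero. The integral at infinity is positive, since the group is compact and the data are invariant.

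At $p$, each pair in the support of $\phi_p$ determines $L'$. So the matrix coefficient of $\phi_p$ is supported on the stabilizer of $L'$ in $\U(V'_p)$, where it is a positive constant. The local integral is therefore positive.

At any other prime $q$, the integral is nonzero for some data if the local theta lift is nonzero \cite[\S11]{gqt}. For split $q$, every irreducible representation of $\GL_3$ lifts to $\GL_4$. For non-split $q$, consider the pairs with the same Gram matrix as the standard hyperbolic pair $(e_1,e_3)$. They form a closed orbit with stabilizer $\U(1)=\{\mathrm{diag}(1,u,1)\}$. It thus suffices that $\pi_q$ and $\pi_q^\vee$ have nonzero $\U(1)$-fixed vectors. They are generic, so their Kirillov models contain $C_c^\infty(E_q^\times)$, on which $\U(1)$ acts by translation. Averaging gives such vectors.

The adelic lift is therefore nonzero. By strong and weak approximation, it is nonzero at a point whose finite part lies in the Siegel Levi subgroup and is trivial at $p$. We absorb this element into $\phi^p$.
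\end{proof}

\begin{prop}\label{prop:relation}
For suitable $N$ prime to $p$, there are a supersingular cycle $s$ on $\cY\otimes\F_{p^2}$ with rational coefficients and an algebraic $f\in\pi'$ such that $s\cdot\omega_f\ne0$ and the pullback of $s$ vanishes in $\CH_1(\tY)_\Q$.
\end{prop}

\begin{proof}
Take $f$ and $\phi=\phi_p\otimes\phi^p$ from Lemma \ref{lem:rallis}, and put $g=\theta(\phi,f)$. Choose $N$ so that $f$ has level $K(N)$ and $\phi=\sum b_\mu\phi_\mu$. Put $\Theta=\sum b_\mu\Theta_\mu$. The Petersson product $s=(\Theta,g)$ lies in the complex span of the cycles $s(T,\mu)$. Let $s(C)$ be its coefficient at $C$. By Proposition \ref{prop:vertical}, the sum $\sum_Cs(C)f(C)$ is a positive multiple of $(g,g)$. So $s\cdot\omega_f\ne0$, by \eqref{eqn:intersect} and the admissibility of $p$.

Let $\beta$ be any linear functional on $\CH_1(\tY)_\C$. By \eqref{eqn:span}, $\beta(s)$ is a combination of the products $(\beta(\mathcal G_\mu),g|_3\delta^{-1})$. By Theorem \ref{thm:modular}, $\beta(\mathcal G_\mu)$ is modular for a congruence subgroup of level prime to $p$. We may average $g|_3\delta^{-1}$ over this subgroup.

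Now $g|_3\delta^{-1}=\theta(\phi',f)$ for another Schwartz function $\phi'$. By strong approximation, the closure of the subgroup contains $\SU(2,2)(\Z_p)$. So the average of $\phi'$ is zero, by Lemma \ref{lem:local}. Hence $\beta(s)=0$ for every $\beta$.

The kernel of the map from the span of the $s(T,\mu)$ to $\CH_1(\tY)_\C$ is defined over $\Q$. So we may replace $s$ by a rational element of this kernel, and $f$ by an algebraic vector.
\end{proof}

\section{Regulator computation}

We now assemble the preceding results and return to the given level $K$.

\begin{proof}[Proof of Main Theorem \ref{mthm:arch}]
Proposition \ref{prop:arch} gives a class $\xi$ and an algebraic vector $\varphi'$ at some level $K(N)$. Since $\pi_f$ is irreducible, a $\Qbar$-linear combination of Hecke correspondences carries the given vector $\varphi$ to $\varphi'$. Let $\xi_\infty$ be the image of $\xi$ under the transpose. It is integral, and $\langle\xi_\infty,\omega_\varphi\rangle=\langle\xi,\omega_{\varphi'}\rangle$.
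\end{proof}

\begin{proof}[Proof of Main Theorem \ref{mthm:ss}]
Take $N$, $s$ and $f$ from Proposition \ref{prop:relation}. Write the pullback of $s$ as $\sum n_i\dv(f_i)$, where the $f_i$ are rational functions on integral two-dimensional subschemes $B_i$ of $\tY$. The generic fibers of the horizontal $B_i$ give a class
\[c=\sum n_i(B_{i,k},f_i)\in\HM(Y_k,\Q(2)).\]
Its boundary above $p$ is the pullback of $s$. The full sum is a higher Chow cycle on $\tY[1/p]$, so $c$ extends at every place not above $p$.

Choose $t$ prime to $p$ as in Lemma \ref{lem:t}, and let $\xi$ be the norm from $k$ to $E$ of $\kappa_t(\mathrm{pr}^*c)$. By Lemma \ref{lem:stable} and Proposition \ref{prop:criterion}, $\xi$ is integral away from $p$. The operator $t$ acts by finite \'etale correspondences on the smooth model at $p$. So $\partial_p\xi$ restricts to $[k:E]\,t^3s$ on the open surface. Since $\omega_f$ is supported on complete curves there,
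\[\partial_p\xi\cdot\omega_f=[k:E]\,(t^3s\cdot\omega_f)\ne0.\]
Finally, we move to level $K$ and to the given vector of $\pi'$ as in the preceding proof, using Hecke correspondences prime to $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:cnf}]
By integrality, $r_p(\xi_w)=0$ for $w\ne p$. So the determinant is $r_\infty(\xi_\infty)\prod_{p\in S}r_p(\xi_p)$, and $r_p(\xi_p)\eqalg\log p$. On the other side,
\[L^S(\Pi,s)=L(\Pi,s)\prod_{p\in S}(1-p^{-2s})(1-\alpha_pp^{-2s})(1-\alpha_p^{-1}p^{-2s}).\]
The function $L(\Pi,s)$ has a simple zero at $0$. The factor at $p$ has a simple zero with derivative $2(2-\alpha_p-\alpha_p^{-1})\log p$. Now apply Main Theorem \ref{mthm:arch}.
\end{proof}

\section{Selmer groups}\label{sec:selmer}

In this section $\pi$ descends, and $\rho=M_\ell(1)$. We first show that there are many admissible primes. Put
\[\mathcal U=\{\sigma\in G_\Q\setminus G_E:\tr\rho(\sigma^2)\ne3\}.\]
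This set is open. Apart from finitely many exceptions, $p$ is admissible exactly when its Frobenius lies in $\mathcal U$.

\begin{lemma}\label{lem:density}
The set $\mathcal U$ is non-empty. Hence the admissible primes contain a set of positive density.
\end{lemma}

\begin{proof}
The tensor induction of $\rho$ to $G_\Q$ has trace $\tr\rho(\sigma^2)$ at $\sigma\notin G_E$. Its restriction to $G_E$ is $\End(\rho)=1\oplus\mathrm{ad}^0\rho$, and $\sigma$ acts on the first summand by $\pm1$. If $\mathcal U$ were empty, then $g\mapsto\tr(\sigma g\mid\mathrm{ad}^0\rho)$ would be a nonzero constant on $G_E$. This is impossible, since $\mathrm{ad}^0\rho$ is semisimple and has no invariants.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{mthm:rank}]
Let $p\ne\ell$ be admissible. The $\ell$-adic class of $\xi_p$ is unramified away from $p$ and $\ell$ \cite[\S2]{scholl2}. It is crystalline at $\ell$, because $X$ has good reduction there and $\xi_p$ is integral \cite{niziol,nekovar}. Its singular part at $p$ is the cycle class of $\partial_p\xi_p$, up to sign \cite[Proposition 2.2]{scholl2}.

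This cycle class pairs non-trivially with $\omega_f$. So it has a nonzero component in the eigenspace of $\pi^\vee$, which is a sum of copies of $M_\ell$. A projection to $M_\ell$ gives a class in $H^1_{f,\{p\}}(E,\rho(1))$ that is ramified at $p$. One projection serves for any finite set of primes. Applying the same argument to $\pi^\vee$ gives such classes for $\rho^\vee(1)$.

\emph{Vanishing of $H^1_f(E,\rho)$.} Let $x$ be a cocycle representing a class in this group. Pair it with the class for $\rho^\vee(1)$ that is ramified at $p$. The sum of the local Tate pairings is zero, and only the term at $p$ can be nonzero. The spaces $H^1_f(E_p,\rho)$ and $H^1(E_p,\rho^\vee(1))/H^1_f$ are dual, and they are lines because $\alpha_p\ne1$. So $x$ is locally trivial at every admissible $p\ne\ell$.

For $\sigma\in\mathcal U$, the operator $\rho(\sigma^2)-1$ has rank $2$. The condition
\begin{equation}\label{eqn:cheb}
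x(\sigma^2)\in\mathrm{Im}(\rho(\sigma^2)-1)
\end{equation}
is therefore closed in $\mathcal U$. It holds for Frobenius elements, so it holds on all of $\mathcal U$ by Chebotarev's theorem.

Fix $\sigma\in\mathcal U$. Since $\rho^c\cong\rho^\vee$, the group $\ker\rho$ is normal in $G_\Q$. For $h\in\ker\rho$, apply \eqref{eqn:cheb} to $\sigma$ and to $\sigma h$. This gives
\[x(h)+x(\sigma^{-1}h\sigma)\in\mathrm{Im}(\rho(\sigma^2)-1).\]
The homomorphism $h\mapsto(x(h),x(\sigma^{-1}h\sigma))$ is $G_E$-equivariant, with values in $\rho\oplus\rho^c$. The summands are irreducible, and they are not isomorphic because $\Pi\not\cong\Pi^\vee$. If $x$ were nonzero on $\ker\rho$, the image would span $\rho\oplus\rho^c$. Then $\rho(\sigma^2)-1$ would be surjective, a contradiction.

So $x$ comes from $H^1(\rho(G_E),\rho)$. This group embeds in the first cohomology of the Lie algebra of $\rho(G_E)$. That Lie algebra is reductive and acts semisimply. It has no invariants, since $\rho$ is irreducible with infinite image. Its first cohomology therefore vanishes, and $H^1_f(E,\rho)=0$. In the same way, $H^1_f(E,\rho^\vee)=0$.

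\emph{The dimension.} The tangent space of $M_\ell(2)$ has dimension $2$ for each of the two embeddings of $E$ in $\Qbar_\ell$. The complex place contributes $-3$ to the Poitou--Tate formula. Hence
\[\dim H^1_f(E,M_\ell(2))=\dim H^1_f(E,\rho^\vee)+4-3=1.\]
Finally, $H^1_{f,S}/H^1_f$ embeds in the sum of the singular quotients at the primes of $S$. Each of these is a line, and the class $\xi_p$ maps onto a generator of the line at $p$ and to zero in the others. So the $\xi_p$ form a basis.
\end{proof}

Main Theorem \ref{mthm:main} follows from Corollary \ref{coro:cnf} and Main Theorem \ref{mthm:rank}.

\end{document}
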